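\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}
\newcommand{\Cred}{C^*_{\mathrm{red}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Problem}
\newtheorem{subsec}[theorem]{}
\numberwithin{equation}{section}

\begin{document}

\title{Simplicity of reduced amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Necessary and sufficient conditions are given for the simplicity of a reduced free product $A_1*_DA_2$, amalgamated over an arbitrary unital C*-algebra $D$ by means of faithful conditional expectations. Only the analogues of trivial and dihedral amalgams of groups are set aside. There are exactly two obstructions to simplicity. One is a pair of ideals of $D$, and the other is a solution of a system of linear inequalities built from the branching rules of the inclusions $D\subseteq A_i$. No unitaries or traces are needed. As one application, a reduced free product of simple C*-algebras, amalgamated over any proper subalgebra, is simple unless both expectations have index two. When $D$ is simple, the criterion becomes $(\iota_1-1)(\iota_2-1)>1$, where $\iota_i$ is the least index of a representation of $A_i$. Reduced HNN extensions and reduced C*-algebras of separated graphs are also treated.
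\end{abstract}
\maketitle

\section{Introduction}

Reduced amalgamated free products, introduced by Voiculescu \cite{Voi} and, over the scalars, by Avitzour \cite{Avi}, are the C*-algebraic counterpart of amalgams of groups. They include the reduced crossed products by such groups and, up to Morita equivalence, the Cuntz algebras and all reduced HNN extensions \cite{Ueda}. Ara and Goodearl used them to define the reduced C*-algebra of a separated graph, and asked when this algebra is simple \cite[Problem 7.1]{AG}. We take up the question for reduced amalgamated free products in general.

Sufficient conditions for simplicity go back to Avitzour \cite{Avi}. Versions with amalgamation were found by McClanahan \cite{McC}, Ivanov \cite{Iva2}, and Ara and Goodearl \cite[Section 4]{AG}. More recent theorems reach the stronger conclusion of selflessness \cite{FKOP, GKPT, KP}. These results ask for unitaries in special position. Exact criteria have been obtained in particular situations. Among them are free products of finite-dimensional algebras with traces, by Dykema \cite{Dyk} and Ivanov \cite{Iva1}, the free graph algebras of Hartglass \cite{Har}, and groups acting on trees \cite{IO, BIO}.

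The present paper gives an exact criterion over an arbitrary unital C*-algebra $D$. Let $A=A_1*_DA_2$ be formed with faithful conditional expectations. We make two nondegeneracy assumptions, which for an amalgam of groups $G_1*_HG_2$ say that $H\ne G_1,G_2$ and that $H$ does not have index two in both factors. Then $A$ is simple if and only if the amalgam is \emph{cofinal} and has no \emph{subcritical weight} (Theorem \ref{main}). Cofinality is a condition on ideals of $D$, $A_1$ and $A_2$. A subcritical weight is a pair of positive functions on a set of irreducible representations of $D$, subject to linear inequalities whose coefficients are local indices of the inclusions $D\subseteq A_i$. Neither condition refers to $A$.

The criterion is often very short. Let $\iota_i$ be the least $C$ such that $C\pi\circ\Phi_i-\pi$ is completely positive for some representation $\pi$ of $A_i$, where $\Phi_i\colon A_i\to D$ is the given expectation. A cofinal amalgam is simple as soon as
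\[
(\iota_1-1)(\iota_2-1)>1 .
\]
When $D$ is simple, cofinality is automatic and this inequality is also necessary (Corollary \ref{simpleD}). When $A_1$ and $A_2$ are simple and $D$ is any common proper subalgebra, $A$ is simple unless both expectations have index two (Corollary \ref{simplefactors}). A reduced HNN extension along simple subalgebras is simple unless it is an ordinary crossed product by $\mathbb Z$ (Corollary \ref{hnn}).

Our method is to extend the states of a quotient of $A$ to a larger algebra, containing the projections onto the two halves of the Fock module. If neither projection can be given the value $1$, we obtain a subcritical weight. Otherwise we obtain a Toeplitz representation of a correspondence over a quotient of $D$, and a theorem of Schweizer \cite{Sch} applies. Extending states to a boundary algebra is an idea from the theory of C*-simple groups \cite{KK, Haa}. The role of these projections as a Bass--Serre tree, and their link with Cuntz--Pimsner algebras, were found by Hasegawa \cite{Has}. Compressions of boundary projections were used for free groups by Kuhn and Steger \cite{KS}. Our indices are local forms of those of Pimsner and Popa \cite{PP} and Watatani \cite{Wat}.

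\begin{subsec}
{\bf Contents.} Notation is fixed in Subsection \ref{background}. In Section \ref{sect:exc} we define subcritical weights and relate them to certain representations, which we call exceptional. Section \ref{sect:pairs} deals with cofinality and with the ideals of $A$ that come from ideals of $D$. The criterion and its numerical forms are proved in Section \ref{sect:simple}. Section \ref{sect:examples} applies them to scalar free products, HNN extensions and separated graphs. Some questions are collected in Section \ref{sect:problems}.
\end{subsec}

\begin{subsec}\label{background}
{\bf Background definitions.}
An \emph{amalgam} consists of unital inclusions of C*-algebras $D\subseteq A_i$ and faithful conditional expectations $\Phi_i\colon A_i\to D$, for $i=1,2$. We fix one, and let $(A,\Phi)$ be its reduced amalgamated product \cite{Voi}. The expectation $\Phi$ extends both $\Phi_i$ and is faithful \cite[Theorem 2.1]{Iva2}. There are conditional expectations $\Psi_i\colon A\to A_i$ with $\Phi\circ\Psi_i=\Phi$ \cite[Lemma 1.1]{BD}. Ideals are closed and two-sided, and representations are unital and nonzero. A Hilbert space carrying a representation is also called a module. Tensor products of modules are interior tensor products over $D$ or over a quotient of $D$.

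Write $i'=3-i$, $a^\circ=a-\Phi(a)$ and $A_i^\circ=\ker\Phi_i$. A \emph{word} of \emph{type} $(i_1,\dots,i_n)$ and \emph{length} $n\ge1$ is a product $a_1\cdots a_n$ with $a_k\in A_{i_k}^\circ$ and $i_{k+1}=i_k'$. It \emph{begins with} $i_1$ and \emph{ends with} $i_n$. A sum of words of one type is \emph{homogeneous}. A \emph{polynomial} of degree at most $r$ is the sum of an element of $D$ and words of length at most $r$. The polynomials form a dense $*$-subalgebra of $A$.

The algebra $A$ acts faithfully on the Hilbert $D$-module
\[
H=L^2(A,\Phi)=D\oplus\bigoplus_{(i_1,\dots,i_n)}H_{i_1}^\circ\otimes\cdots\otimes H_{i_n}^\circ ,
\]
where $H_i=L^2(A_i,\Phi_i)=D\oplus H_i^\circ$. We write $\hat x$ for the image of $x\in A$ in $H$, and $\|x\|_2=\|\hat x\|$. The adjointable and compact operators are denoted by $\calL(H)$ and $\calK(H)$, and $\theta_{\xi,\eta}(\zeta)=\xi\langle\eta,\zeta\rangle$. Let $P_0$ be the projection onto $D$, let $P_i$ be the projection onto the summands with $i_1=i$, and put $Q_i=1-P_i$. These projections commute with $D$, and
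\begin{equation}\label{Q}
Q_1+Q_2=1+P_0,\qquad Q_iaQ_i=\Phi(a)Q_i\quad(a\in A_i).
\end{equation}
In particular $A_i^\circ$ maps $Q_iH$ into $P_iH\subseteq Q_{i'}H$.

\begin{definition}
The inclusion $D\subseteq A_i$ is \emph{strict} if the elements $\Phi(a^*a)$, $a\in A_i^\circ$, generate $D$ as an ideal. Equivalently, $\sum_j\Phi(a_j^*a_j)=1$ for finitely many $a_j\in A_i^\circ$. The amalgam is \emph{strict} if both inclusions are. It is \emph{dihedral} if the left action maps $D$ onto $\calK(H_i^\circ)$ for both $i$.
\end{definition}

If $D$ is simple, strictness just means $A_i\ne D$. The same is true if $A_i$ is simple, by Lemma \ref{indexlemma}(1) below. For $D=\C$, the dihedral amalgams are those with $A_1\cong A_2\cong\C^2$.
\end{subsec}

\section{Exceptional representations}\label{sect:exc}

This section describes the obstruction to simplicity that depends on the size of the expectations. Strictness is not assumed here.

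\begin{definition}
The \emph{index} $\Ind(\pi)\in[1,\infty]$ of a representation $\pi$ of $A_i$ on $K$ is the least $C$ such that $C\pi\circ\Phi-\pi$ is completely positive, and is $\infty$ if there is no such $C$. We let $\iota_i$ be the infimum of the indices of the representations of $A_i$.
\end{definition}

The index is finite exactly when $\hat a\otimes\xi\mapsto\pi(a)\xi$ defines a bounded operator $M\colon H_i\otimes K\to K$, and then $\Ind(\pi)=\|M\|^2$. Let $m$ be the restriction of $M$ to $H_i^\circ\otimes K$. For $X\in\pi(D)'$ put $\Lambda(X)=m(1\otimes X)m^*$. This is a positive map on $\pi(D)'$. Since $M$ is an $A_i$-module map,
\[
X+\Lambda(X)=M(1\otimes X)M^*\in\pi(A_i)' .
\]

Suppose that $\sigma$ is irreducible and of finite index. Then $\omega_\sigma(X):=X+\Lambda(X)$ is a scalar. We have $\omega_\sigma(1)=\Ind(\sigma)$, and $\omega_\sigma(e)\ge1$ for every nonzero projection $e\in\sigma(D)'$. Hence $\sigma|_D$ is a sum of at most $\Ind(\sigma)$ irreducible representations, its \emph{constituents}. Let $\widehat D$ be the set of classes of irreducible representations of $D$. For $v\in\widehat D$ we define the \emph{local index}
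\[
\iota(\sigma,v)=\omega_\sigma(\text{projection onto the $v$-isotypic subspace}).
\]
It is at least $1$ if $v$ is a constituent and is $0$ otherwise, and $\sum_v\iota(\sigma,v)=\Ind(\sigma)$.

\begin{lemma}\label{indexlemma}
\begin{enumerate}
\item The infimum $\iota_i$ is attained at an irreducible representation. The inclusion $D\subseteq A_i$ is strict if and only if $\iota_i>1$, if and only if no representation of $A_i$ vanishes on $A_i^\circ$.
\item Let $K_0$ be an irreducible $D$-module and $C<\infty$. Then $H_i\otimes K_0$ has at most $C$ mutually orthogonal nonzero $A_i$-submodules of index at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition $\Ind(\pi)\le C$ says that certain matrices over $A_i$ become positive under $\pi$. So it holds exactly when $\pi$ vanishes on some ideal $N_C$. These ideals increase as $C$ decreases, and they are proper for $C>\iota_i$. As $A_i$ is unital, some irreducible representation vanishes on all $N_C$ with $C>\iota_i$.

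Index $1$ means $m=0$, that is, $\pi(A_i^\circ)=0$. In that case $\pi=\pi\circ\Phi$ kills $\Phi(a^*a)$ for $a\in A_i^\circ$, so the inclusion is not strict. Conversely, $\Phi$ is multiplicative on $A_i$ modulo the ideal generated by these elements. If this ideal is proper, we obtain a representation vanishing on $A_i^\circ$.

(2) Let $p_1,\dots,p_N$ be the projections onto such submodules. The compression of $p_k$ to $\hat1\otimes K_0$ is a scalar $\alpha_k$, and $\sum\alpha_k\le1$. For $\zeta=\sum_j\hat a_j\otimes\xi_j$ we have $p_k\zeta=\sum_ja_jp_k(\hat1\otimes\xi_j)$, so $\|p_k\zeta\|^2\le C\alpha_k\|\zeta\|^2$. Thus $\alpha_k\ge1/C$.
\end{proof}

\begin{definition}\label{defweight}
A \emph{subcritical weight} is a nonempty set $S\subseteq\widehat D$ with functions $c_1,c_2\colon S\to[1,\infty)$ having the following property. For each $v\in S$ and each $i$, there is an irreducible representation $\sigma$ of $A_i$ of finite index, whose constituents include $v$ and lie in $S$, such that
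\begin{equation}\label{weight}
\sum_{u\in S}\iota(\sigma,u)\,c_i(u)\le c_1(v)+c_2(v).
\end{equation}
\end{definition}

\begin{definition}\label{defexc}
Let $\pi_1,\pi_2$ be representations of $A_1,A_2$ on one Hilbert space, with a common restriction $\pi$ to $D$. They form an \emph{exceptional representation} if there are invertible positive operators $X_1,X_2\in\pi(D)'$ such that $X_1+X_2\ge1$ and the maps
\[
a\longmapsto\pi(\Phi(a))X_i^{-1}-\pi_i(a)\qquad(a\in A_i)
\]
are completely positive.
\end{definition}

Write $M_i,m_i,\Lambda_i$ for the maps attached to $\pi_i$. The last condition says that $M_i$ is bounded and $M_i^*M_i\le1\otimes X_i^{-1}$. Equivalently, $X_i+\Lambda_i(X_i)\le1$. Therefore
\begin{equation}\label{subinv}
X_i\le1,\qquad \Lambda_i(X_i)\le X_{i'} .
\end{equation}

\begin{proposition}\label{weights}
The amalgam has an exceptional representation if and only if it has a subcritical weight.
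\end{proposition}

\begin{proof}
Take an exceptional representation on $K$, with $X_i\ge\delta>0$. Then $\Ind(\pi_i)\le1/\delta$. The conditions of Definition \ref{defexc} persist in every representation of the C*-algebra generated by the $\pi_i(A_i)$ and the $X_i$. By extending a pure state of $\pi(D)$ to that algebra, we may assume that $K$ contains an irreducible $D$-submodule.

If $K_0$ is any such submodule, the polar decomposition of $M_i|_{H_i\otimes K_0}$ embeds the $A_i$-module generated by $K_0$ into $H_i\otimes K_0$. By Lemma \ref{indexlemma}(2) this module is a finite sum of irreducible $A_i$-modules. Each of them has finite index, and so is a finite sum of irreducible $D$-modules. Hence the closed span of all irreducible $D$-submodules is invariant under $A_1,A_2,X_1,X_2$, and we may assume that it is $K$. Now $\pi,\pi_1,\pi_2$ are direct sums of irreducible representations.

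Let $S$ be the set of classes occurring in $\pi$. Let $c_i(v)$ be the least point of the spectrum of $X_i$ on the $v$-isotypic subspace $K_v$, and regard $c_i$ as a central element of $\pi(D)''$. By \eqref{subinv}, $X_{i'}\ge\Lambda_i(c_i)$. On an irreducible summand $\sigma$ of $\pi_i$, the operator $c_i+\Lambda_i(c_i)$ is the scalar $\sum_u\iota(\sigma,u)c_i(u)$. Only finitely many classes $\sigma$ occurring in $\pi_i$ have a given constituent $v$, again by Lemma \ref{indexlemma}(2). Choose one for which this scalar is least. Restricting the inequality $X_{i'}\ge\Lambda_i(c_i)$ to $K_v$ gives \eqref{weight}. Thus $(c_1/\delta,c_2/\delta)$ is a subcritical weight.

Conversely, take a subcritical weight and put $t=c_1+c_2$. Rescale so that $\inf t=1$; then $c_i\ge\delta$ for some $\delta>0$. Given $0<\varepsilon<\delta/2$, choose $v_0\in S$ with $t(v_0)\le1+\varepsilon$. We build a Hilbert space as an orthogonal sum of irreducible $D$-modules, called cells. Begin with a cell of class $v_0$, and call it both $1$-open and $2$-open. For each $i$-open cell $p$, of class $v$, take $\sigma$ as in Definition \ref{defweight} and split its space into irreducible $D$-modules. Identify one of class $v$ with $p$, and adjoin the others as new, $i'$-open cells. Let $A_i$ act by $\sigma$ on this block of cells. After countably many steps every cell lies in exactly one block for each $i$. So we have representations $\pi_1,\pi_2$ agreeing on $D$.

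On a cell of class $v$, let $X_i$ be the scalar $1-c_{i'}(v)=c_i(v)-(t(v)-1)$ if the cell is $i$-open, and $c_i(v)$ otherwise. Then $X_1+X_2\ge1-\varepsilon$. On the block attached to $p$ as above,
\[
X_i+\Lambda_i(X_i)=\sum_u\iota(\sigma,u)c_i(u)-\omega_\sigma(p)(t(v)-1)\le1 ,
\]
because $\omega_\sigma(p)\ge1$ and $t(v)\ge1$. On the first cell $X_i\ge\delta/2$. If $X_i(p)\ge\delta/2$ and $q$ is another cell of the block, then the last inequality gives $X_i(p)+X_i(q)\le1$, so $X_{i'}(q)\ge\delta/2$. By induction, $\delta/2\le X_i\le1$ everywhere.

Carry out this construction on spaces $K_n$, with $\varepsilon_n\to0$. Any representation of $\prod B(K_n)/\bigoplus B(K_n)$ then yields an exceptional representation.
\end{proof}

Exceptional representations will arise in the following way.

\begin{lemma}\label{compress}
Let $\calL(H)$ be represented on a Hilbert space, and let $K\ne0$ be a closed $A$-invariant subspace. If the compressions $X_1,X_2$ of $Q_1,Q_2$ to $K$ are invertible, then the representation of $A$ on $K$ is exceptional.
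\end{lemma}

\begin{proof}
The $X_i$ commute with $D$, and $X_1+X_2\ge1$. For $a_k\in A_i$ and $\xi_k\in K$, the projection of $\sum a_kQ_iX_i^{-1}\xi_k$ to $K$ is $\sum a_k\xi_k$. By \eqref{Q}, the first vector has the same norm as $\sum\hat a_k\otimes X_i^{-1/2}\xi_k$. Hence $M_i^*M_i\le1\otimes X_i^{-1}$.
\end{proof}

Definition \ref{defexc} concerns representations of the full amalgamated product. We now pass to the reduced one.

\begin{proposition}\label{tempered}
If there is an exceptional representation, then there are a representation $\rho$ of $A$ and a constant $C$ such that
\begin{equation}\label{bounded}
\bigl[\rho(w_k^*w_l)\bigr]_{k,l}\le C\bigl[\rho(\Phi(w_k^*w_l))\bigr]_{k,l}
\end{equation}
for all finite families $(w_k)$ of homogeneous elements of the same type.
\end{proposition}

\begin{proof}
View the exceptional representation as a representation $\pi$ of the full amalgamated product $A^f$ on $K$. For a type $\mathbf i=(i_1,\dots,i_n)$ define recursively
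\[
m_{\mathbf i}=m_{i_1}(1\otimes m_{(i_2,\dots,i_n)})\colon H_{i_1}^\circ\otimes\cdots\otimes H_{i_n}^\circ\otimes K\to K .
\]
It sends $\hat a_1\otimes\cdots\otimes\hat a_n\otimes\xi$ to $\pi(a_1)\cdots\pi(a_n)\xi$. By \eqref{subinv} and induction, $m_{\mathbf i}(1\otimes X_{i_n})m_{\mathbf i}^*\le X_{i_1'}\le1$. So $\|m_{\mathbf i}\|^2\le C:=\max_i\|X_i^{-1}\|$. This says that $\pi$ satisfies \eqref{bounded}, with the $w_k$ read in $A^f$.

For $0<t<1$ define a bounded operator $R_t\colon H\otimes K\to K$ to be the identity on $D\otimes K$ and $t^nm_{\mathbf i}$ on the summand of type $\mathbf i$ and length $n$. Let $\lambda$ be the representation of $A^f$ on $H\otimes K$, which factors through $A$. For $a\in A_i$ write $\lambda(a)=a_-+a_0+a_+$, where the three terms change length by $-1,0,1$. Checking on elementary tensors gives
\[
\pi(a)R_t=R_t(ta_-+a_0+t^{-1}a_+).
\]
Put $r_t=R_t/\|R_t\|$. It follows that $\|\pi(x)r_t-r_t\lambda(x)\|\to0$ as $t\to1$, for all $x\in A^f$. Choose unit vectors $\xi_t$ with $\|r_tr_t^*\xi_t-\xi_t\|\to0$. Then the vector functional of $\xi_t$ in $\pi$ and that of $r_t^*\xi_t$ in $\lambda$ differ by a functional tending weak* to zero. A cluster point of the former is a state of $A^f$ vanishing on both $\ker\pi$ and $\ker\lambda$. Its GNS representation is the required $\rho$.
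\end{proof}

\section{Invariant pairs of ideals}\label{sect:pairs}

Throughout this section the amalgam is assumed to be strict.

\begin{definition}
A pair $J=(J_1,J_2)$ of ideals of $D$ is \emph{invariant} if
\[
\Phi(A_i^\circ J_iA_i^\circ)\subseteq J_{i'}\qquad(i=1,2).
\]
By strictness, either both $J_i$ equal $D$ or neither does. In the second case $J$ is \emph{proper}. The amalgam is \emph{cofinal} if, for every proper invariant pair $J$ and each $i$, no nonzero ideal of $A_i$ is mapped into $J_{i'}$ by $\Phi$.
\end{definition}

Cofinality holds if $(0,0)$ is the only proper invariant pair, and also if $A_1$ and $A_2$ are simple. Since $D$ is unital, every proper invariant pair is contained in a maximal proper invariant pair, which we call a \emph{maximal pair}.

A proper invariant pair $J$ gives full correspondences $F_i=H_i^\circ/H_i^\circ J_{i'}$, with $D/J_i$ acting on the left and $D/J_{i'}$ on the right. Cofinality says that $A_i$ always acts faithfully on
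\begin{equation}\label{quotientmodule}
H_i/H_iJ_{i'}=D/J_{i'}\oplus F_i .
\end{equation}
We call $J$ \emph{dihedral} if the left action maps $D$ onto $\calK(F_i)$ for both $i$. This property passes to larger proper invariant pairs.

Let $\calW_n$ be the span of the words of length greater than $n$ that end with $2$. For $y\in A$ put
\[
\nu_J(y)=\lim_{n\to\infty}\ \sup\bigl\{\|\Phi(w^*y^*yw)+J_1\|^{1/2}: w\in\calW_n,\ \|w\|_2\le1\bigr\},
\]
and let $I(J)=\{y\in A:\nu_J(y)=0\}$.

\begin{lemma}\label{IJ}
For a proper invariant pair $J$, the set $I(J)$ is a proper ideal of $A$. It contains every ideal $L$ of $A_i$ with $\Phi(L)\subseteq J_{i'}$. In particular, if $A$ is simple then the amalgam is cofinal.
\end{lemma}

\begin{proof}
The function $\nu_J$ is a seminorm dominated by the norm, and $\nu_J(xy)\le\|x\|\nu_J(y)$. A polynomial $x$ of degree at most $r$ maps $\calW_{n+r}$ into $\calW_n$, so $\nu_J(yx)\le\nu_J(y)\|x\|$. Thus $I(J)$ is an ideal. By strictness there are words $w$ of every type with $\Phi(w^*w)\notin J_1$. Multiplying $w$ on the right by a function of $\Phi(w^*w)$ shows that $\nu_J(1)=1$.

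Each word in $\calW_1$ has the form $aw$, where $a\in A_i$ and $w$ is a word beginning with $i'$ and ending with $2$. For $x\in L$, invariance gives
\[
\Phi(w^*a^*x^*xaw)=\Phi\bigl(w^*\Phi(a^*x^*xa)w\bigr)\in J_1 .
\]
Hence $\nu_J(x)=0$.
\end{proof}

A correspondence $F$ over a unital C*-algebra $B$ is \emph{minimal} if $0$ and $B$ are the only ideals $L$ with $\langle F,LF\rangle\subseteq L$. It is \emph{periodic} if $F^{\otimes n}\cong B$ as correspondences, for some $n\ge1$.

\begin{lemma}\label{maximal}
Let $J$ be a maximal pair. Then $F=F_1\otimes F_2$ is a full minimal correspondence over $D/J_1$ with injective left action. If it is periodic, then $J$ is dihedral.
\end{lemma}

\begin{proof}
The kernels of the actions of $D$ on $F_1$ and $F_2$ form a proper invariant pair containing $J$. Hence $D/J_i$ acts faithfully on $F_i$, and $F$ is full with injective left action. Suppose that $L\supseteq J_1$ is an ideal with $\langle F,LF\rangle\subseteq L/J_1$. Then $L$ and the ideal generated by $J_2$ and $\Phi(A_1^\circ LA_1^\circ)$ form an invariant pair containing $J$. So $L$ is $J_1$ or $D$.

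Suppose that $F^{\otimes n}\cong B:=D/J_1$. For $E=F_1$ or $E=F$ we then have $E\otimes G\cong B$, where $G$ has injective left action. The map $T\mapsto T\otimes1$ embeds $\calL(E)$ in $\calL(B)=B$, so $B$ maps onto $\calL(E)$. If $(e_\lambda)$ is an approximate unit of $\calK(E)$, then $e_\lambda\otimes1\to1$ on the generator of $B$, hence in norm. Thus $\calK(E)=\calL(E)$. So $F_1$ and $F_1\otimes F_2$ are imprimitivity bimodules, and therefore $F_2$ is one too.
\end{proof}

A simple amalgam can have nonzero proper invariant pairs. This happens for the Cuntz algebras, as in Example \ref{separated}. The next result explains why such pairs do no harm. We write $L^\perp$ for the annihilator of an ideal $L$ of $D$.

\begin{proposition}\label{nonzero}
Assume that the amalgam is cofinal, and let $J\ne(0,0)$ be a maximal pair.
\begin{enumerate}
\item $J_1=J_2^\perp$ and $J_2=J_1^\perp$.
\item $I(J)=0$.
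\item If $J$ is dihedral, then the amalgam is dihedral.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ideal $J_1\cap J_2$ acts as zero on \eqref{quotientmodule}, so it is zero. Let $d\in J_{i'}^\perp$, $a\in A_i^\circ$ and $e\in J_i$. Then $d\,\Phi(aee^*a^*)d^*\in dJ_{i'}d^*=0$, so $dae=0$ by faithfulness. Hence $\Phi(A_i^\circ J_{i'}^\perp A_i^\circ)\subseteq J_i^\perp$. Thus $(J_2^\perp,J_1^\perp)$ is an invariant pair containing $J$. It is proper because $J\ne(0,0)$, so it equals $J$.

(2) Let $y\in I(J)$ be positive. Let $t_n^i$ be the supremum of $\|\Phi(w^*yw)\|$ over all $w=w_0d$ with $\|w\|_2\le1$, where $d\in J_i$ and $w_0$ is homogeneous of length $n$ and ends with $i$. For $n=0$ we take $w_0=1$. We claim that
\begin{equation}\label{monotone}
t_n^i\le t_{n+1}^{i'} .
\end{equation}
Given such a $w$, put $x=\Psi_{i'}(w^*yw)\in d^*A_{i'}d$. As $A_{i'}$ acts faithfully on $H_{i'}/H_{i'}J_i$,
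\[
\|\Phi(w^*yw)\|\le\|x\|=\sup\bigl\{\|\Phi(a^*xa)+J_i\|:a\in A_{i'},\ \|a\|_2\le1\bigr\}.
\]
Since $d\in J_i$, replacing $a$ by $a^\circ$ does not change $\Phi(a^*xa)+J_i$, and it does not increase $\|a\|_2$. By (1), the norm of $b+J_i$, for $b\in D_+$, is the supremum of $\|e^*be\|$ over the contractions $e\in J_{i'}$. So $\|x\|$ is a supremum of numbers $\|\Phi(w'^*yw')\|$ with $w'=wa^\circ e$. These $w'$ are admissible for $t_{n+1}^{i'}$, which proves \eqref{monotone}.

The quotient map $D\to D/J_1$ is isometric on $J_2$, and $y^{1/2}\in I(J)$. Hence $t_n^2\to0$. By \eqref{monotone}, $t_0^1=t_0^2=0$. Therefore $\Phi(y)\in J_1^\perp\cap J_2^\perp=0$, and $y=0$.

(3) Write the faithful action of $a\in A_i$ on \eqref{quotientmodule} as a $2\times2$ matrix. Its first diagonal entry is given by $\Phi(a)$. By hypothesis its second is given by some $b\in D$. For $d,e\in J_{i'}$ the elements $dae$ and $dbe$ act in the same way, so $dae=dbe$. Applying $\Phi$ gives $d(\Phi(a)-b)e=0$, whence $\Phi(a)-b\in J_{i'}^\perp=J_i$. Thus the diagonal part of the matrix of $a$ is the matrix of $\Phi(a)$.

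Elements of $A_i^\circ$ therefore have off-diagonal matrices, and $A_i^\circ A_i^\circ\subseteq D$. So for $a,c\in A_i^\circ$, the operator $\theta_{\hat a,\hat c}$ on $H_i^\circ$ is left multiplication by $ac^*\in D$. By strictness these products span $D$.
\end{proof}

The zero pair needs a different argument. Its first half adapts the familiar fact that left and right multiplications in a free product commute modulo compact operators. For the relation between compactness and finite index used in the second half, compare \cite{KPW}.

\begin{proposition}\label{zero}
The ideal $I(0,0)$ is contained in $\calK(H)$. If it is nonzero, then $A$ has an exceptional representation.
\end{proposition}

\begin{proof}
Fix $j\in\{1,2\}$ and $n\ge1$. Let $p=p_j$ be the projection onto the summands of $H$ whose type ends with $j$. Let $G$ be a summand of length greater than $n$ that begins with $j'$ and ends with $2$. Concatenation defines an isometry $U\colon pH\otimes G\to H$ with range in the closure of $\calW_n$. By strictness and faithfulness, $D$ acts faithfully on each $H_i^\circ$, hence on $G$. So $T\mapsto T\otimes1$ is isometric.

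Call an operator on $pH\otimes G$ negligible if it is a norm limit of sums of operators $S(T\otimes1)$, with $T$ compact and $S$ bounded. For $a\in A_1\cup A_2$ we have
\[
(1-p)ap=P_0ap,\qquad aU-U(pap\otimes1)=P_0ap\otimes1,
\]
where $D\otimes G$ is identified with $G\subseteq H$. As $P_0$ is compact, it follows for products of such elements, and then for all $y\in A$, that $[p,y]$ is compact and $yU-U(pyp\otimes1)$ is negligible. For an approximate unit $(e_\lambda)$ of $\calK(pH)$ we deduce
\[
\limsup_\lambda\|pyp(1-e_\lambda)\|\le\|yU\| .
\]
If $y\in I(0,0)$, the right side tends to $0$ as $n\to\infty$, so $pyp$ is compact. Since $P_0+p_1+p_2=1$, the operator $y$ is compact.

Now suppose $I(0,0)\ne0$. It contains positive elements $y\ne0$ and $e$ with $ye=y$. Choose a finite sum $T=\sum_k\theta_{\hat a_k,\hat b_k}$, with $a_k,b_k\in A$, such that $r=e-T$ has norm less than $1$. Then $y=yT(1-r)^{-1}$. Since $x\mapsto\hat x$ is injective, there are $\eta_k\in H$ with
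\begin{equation}\label{finiterank}
yx=\sum_kya_k\langle\eta_k,\hat x\rangle\qquad(x\in A).
\end{equation}

Let $\pi$ be an irreducible representation of $A$ on $K$ with $\pi(y)\ne0$. On the algebraic tensor product of $A$ and $K$, with the seminorm from $H\otimes K$, define $R(x\otimes\xi)=\pi(x)\xi$. This is an $A$-module map. By \eqref{finiterank}, $\pi(y)R$ is bounded, and hence so is $\pi(yx)R$ for each $x\in A$. By Kadison's transitivity theorem, every vector of $K$ lies in the range of some $\pi(x^*y)$. Thus $R$ is weakly bounded, and so it extends to a bounded operator $H\otimes K\to K$. The operator $RR^*$ is scalar, so $V=R^*/\|R\|$ identifies $K$ with an $A$-invariant subspace of $H\otimes K$. Finally $V^*Q_iV\ge V^*P_0V=\|R\|^{-2}$, and Lemma \ref{compress} applies.
\end{proof}

To see that exceptional representations really obstruct simplicity, we must know when \eqref{bounded} can hold in $A$ itself.

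\begin{proposition}\label{growth}
If \eqref{bounded} holds for a faithful representation of $A$, then there is a dihedral maximal pair.
\end{proposition}

\begin{proof}
The hypothesis gives $\|w\|^2\le C\|w\|_2^2$ for homogeneous $w$. So each summand $W=H_{j_1}^\circ\otimes\cdots\otimes H_{j_n}^\circ$ may be viewed as a closed subspace of $A$, on which \eqref{bounded} holds.

\smallskip\noindent{\bf Step 1:} \emph{If $K$ is an irreducible $D$-module, then $W\otimes K$ has at most $2C^2$ mutually orthogonal nonzero $D$-submodules.}

Pick unit vectors $\zeta_1,\dots,\zeta_N$ in such submodules, and a unit vector $\xi\in K$. The algebra $\calK(D^N\oplus W)$ acts irreducibly on $K^N\oplus(W\otimes K)$. Kadison's transitivity theorem therefore gives $w_j\in W$ with $\hat w_j\otimes\xi=\zeta_j$ and $\|[\Phi(w_j^*w_l)]\|\le2$. By \eqref{bounded}, $\|\sum w_jw_j^*\|\le2C$.

For $z\in\mathbb T^N$ put $w=\sum z_jw_j$ and $\zeta=\sum z_j\zeta_j$. In $H\otimes K$ we have $\langle w(\hat1\otimes\xi),\zeta\rangle=N$. Applying \eqref{bounded} to $w^*$ gives
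\[
N^2\le\langle ww^*\zeta,\zeta\rangle\le C\sum_l\langle\Phi(ww^*)\zeta_l,\zeta_l\rangle .
\]
Averaging over $z$ yields $N^2\le2C^2N$.

\smallskip\noindent{\bf Step 2:} \emph{A sequence of irreducible modules.}

Choose $W$ and $K$ for which the number of submodules in Step 1 is largest. Let $K_0$ be one of these submodules, and put $i_1=j_1'$ and $i_{k+1}=i_k'$. By strictness, tensoring with $H_i^\circ$ sends nonzero modules to nonzero modules. So by maximality, $K_0$ and all the modules $K_k=H_{i_k}^\circ\otimes K_{k-1}$ are irreducible.

For $a\in A_{i_k}^\circ$ let $\ell_k(a)\colon K_{k-1}\to K_k$ be the map $\xi\mapsto\hat a\otimes\xi$. Define
\[
\mu_k\colon H_{i_k}^\circ\otimes K_k\to K_{k-1},\qquad \mu_k(\hat b\otimes\xi)=\ell_k(b^*)^*\xi .
\]
This is multiplication in $H\otimes K_0$ followed by projection onto $K_{k-1}$, so it is bounded by \eqref{bounded}. It is a nonzero $D$-module map, so $\mu_k\mu_k^*$ is a scalar $s_k>0$, and $H_{i_k}^\circ\otimes K_k\cong K_{k-1}\oplus\ker\mu_k$. Inductively, $H_{i_1}^\circ\otimes\cdots\otimes H_{i_n}^\circ\otimes K_n$ has orthogonal nonzero submodules indexed by those $k\le n$ with $\ker\mu_k\ne0$. By Step 1 there is $k_0$ such that $\mu_k$ is injective for $k>k_0$. For such $k$ we have $\mu_k^*\mu_k=s_k$, which says that
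\begin{equation}\label{bimodule}
\ell_k(a)\ell_k(b)^*=s_k\Phi(ab^*)\quad\text{on }K_k\qquad(a,b\in A_{i_k}^\circ).
\end{equation}

\smallskip\noindent{\bf Step 3:} \emph{The pair.}

Let $J_i$ be the common annihilator of the $K_k$ with $k\ge k_0$ and $i_k=i$. Then $J$ is a proper invariant pair. The algebra $\calL(F_i)$ acts faithfully on the sum of the $K_k$ with $k>k_0$ and $i_k=i$, and we consider only these $k$.

Choose $a_j\in A_i^\circ$ with $\sum\Phi(a_j^*a_j)=1$, and put $T=\sum\theta_{\widehat{a_j^*},\widehat{a_j^*}}$. By \eqref{bimodule}, $T$ acts on $K_k$ as $s_k$, and
\[
1\le\sum\|\ell_k(a_j)\|^2\le s_k\sum\|a_j\|^2 .
\]
So $T$ is invertible on $F_i$, and $\calK(F_i)=\calL(F_i)$. The element $c=\sum\langle\hat a_j,T\hat a_j\rangle$ of $D$ acts on $K_{k-1}$ as $s_k$. By \eqref{bimodule} again, $\theta_{\hat a,\hat b}$ and $\Phi(acb^*)$ act in the same way on every $K_k$, and hence on $F_i$. Thus $J$ is dihedral, and so is any maximal pair containing it.
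\end{proof}

\section{Simplicity in $A_1*_DA_2$}\label{sect:simple}

We need the following result on the Cuntz--Pimsner algebra $\calO_F$ of a correspondence \cite{Pim}.

\begin{theorem}\label{schweizer}\cite[Theorem 3.9]{Sch}
Let $F$ be a full correspondence over a unital C*-algebra, with unital and injective left action. Then $\calO_F$ is simple if and only if $F$ is minimal and not periodic.
\end{theorem}

\begin{corollary}\label{coefficient}
Let $F$ be such a correspondence over $B$, minimal and not periodic, and let $(\pi,\psi)$ be a unital Toeplitz representation of $F$. Let $d\in B$ and $z_t,z_t'\in F^{\otimes t}$ for $1\le t\le n$. If the operator
\[
\pi(d)+\sum_{t=1}^n\bigl(\psi^{\otimes t}(z_t)+\psi^{\otimes t}(z_t')^*\bigr)
\]
is positive, then $d\ge0$.
\end{corollary}

\begin{proof}
Let $\mathcal A=C^*(\pi(B),\psi(F))$. Let $\mathcal C$ be the image in $\mathcal A$ of the kernel of the map from the Toeplitz algebra of $F$ onto $\calO_F$. This ideal is generated by elements $c$ with $c\,\psi(F)=0$. So it has a dense set of elements, each of which annihilates $\psi(F)^k$ for large $k$.

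Choose $x_j\in F$ with $\sum\langle x_j,x_j\rangle=1$, and let $T(a)=\sum\psi(x_j)^*a\psi(x_j)$. Then $T(1)=1$, while $T^k(c)\to0$ for all $c\in\mathcal C$. Hence $\mathcal A/\mathcal C$ is a nonzero quotient of $\calO_F$. By Theorem \ref{schweizer} it is $\calO_F$. Map the given operator to $\calO_F$ and average over the gauge action.
\end{proof}

We can now locate the ideals of $A$.

\begin{theorem}\label{ideals}
Assume that the amalgam is strict, and let $I$ be a proper ideal of $A$. Then at least one of the following holds.
\begin{enumerate}
\item $I$ is the kernel of an exceptional representation of $A$.
\item $I\subseteq I(J)$ for some maximal pair $J$.
\item Some maximal pair is dihedral.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\calL(H)$ act in its universal representation, and let $K$ be the space of vectors annihilated by $I$. This space is $A$-invariant. Every state of $A/I$ extends to $\calL(H)$, so the kernel of the action of $A$ on $K$ is $I$. Let $X_i$ be the compression of $Q_i$ to $K$. If both $X_i$ have norm less than $1$, then both are invertible, since $X_1+X_2\ge1$. In that case (1) holds by Lemma \ref{compress}.

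So suppose that some $X_i$ has norm $1$. By weak* compactness, some state of $\calL(H)$ vanishes on $I$ and takes the value $1$ at $Q_i$. Hence the $D$-invariant spaces
\[
K_j=\{\xi\in K:Q_{j'}\xi=\xi\}\qquad(j=1,2)
\]
are not both zero. By \eqref{Q}, $A_j^\circ K_{j'}\subseteq K_j$ and
\[
\langle da\xi,b\eta\rangle=\langle\Phi(b^*da)\xi,\eta\rangle
\qquad(a,b\in A_j^\circ,\ d\in D,\ \xi,\eta\in K_{j'}).
\]
So the annihilators $N_j$ of $K_j$ in $D$ form a proper invariant pair. Let $J$ be a maximal pair containing it. Assume that (3) fails. By Lemma \ref{maximal}, Corollary \ref{coefficient} applies to $F=F_1\otimes F_2$.

Put $K'=\{\xi\in K_1:J_1\xi=0\}$. Since $D/N_1$ acts faithfully on $K_1$, any state of $D/J_1$ is a weak* limit of convex combinations of vector states from $K_1$. A cluster point of these combinations on $\calL(H)$ vanishes on $I$, $P_2$ and $J_1$. Hence $K'\ne0$. The space $K'$ is invariant under $D$. By invariance of $J$, it is also invariant under all products $ab$ with $a\in A_1^\circ$ and $b\in A_2^\circ$. By \eqref{Q}, the formula $\psi(\hat a\otimes\hat b)=ab|_{K'}$ defines a unital Toeplitz representation of $F$ on $K'$.

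Let $y\in I$ be positive and let $\varepsilon>0$. Choose a self-adjoint polynomial $y'$, of degree at most $r$, with $\|y-y'\|\le\varepsilon$. Then $y'\le\varepsilon$ on $K$. For $w\in\calW_r$, the element $x=w^*(\varepsilon-y')w$ is therefore positive on $K$.

Both $w$ and $(\varepsilon-y')w$ are sums of words ending with $2$. If $u,u'$ are such words, then $u^*u'-\Phi(u^*u')$ is a sum of words that begin or end with $2$. This follows by induction on length, on splitting the product of the two innermost letters into its expectation and its centered part when they lie in the same $A_i$. Words that both begin and end with $2$ have zero compression to the range of $Q_2$. The remaining words are products of elements $ab$ as above, or adjoints of such products. So the compression of $x$ to $K'$ has the form considered in Corollary \ref{coefficient}, with $d=\Phi(x)+J_1$. We conclude that
\[
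\Phi(w^*yw)\le2\varepsilon\,\Phi(w^*w)\quad\text{modulo }J_1\qquad(w\in\calW_r).
\]
Thus $\nu_J(y^{1/2})^2\le2\varepsilon$. As $\varepsilon$ was arbitrary, $y\in I(J)$, and (2) holds.
\end{proof}

Here is our main result.

\begin{theorem}\label{main}
Let $D\subseteq A_1$ and $D\subseteq A_2$ be unital inclusions of C*-algebras with faithful conditional expectations, and let $A$ be the reduced amalgamated product. Assume that the amalgam is strict and not dihedral. The following are equivalent.
\begin{enumerate}
\item $A$ is simple.
\item The amalgam is cofinal and has no exceptional representation.
\item The amalgam is cofinal and has no subcritical weight.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (2) and (3) are equivalent by Proposition \ref{weights}. Condition (1) implies cofinality by Lemma \ref{IJ}, so we may assume that the amalgam is cofinal. Then no maximal pair is dihedral. For the zero pair this is our hypothesis, and for the others it follows from Proposition \ref{nonzero}(3).

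Suppose that $A$ is simple and that there is an exceptional representation. The representation given by Proposition \ref{tempered} is then faithful. By Proposition \ref{growth} there is a dihedral maximal pair, a contradiction. So (1) implies (2).

Assume (2), and let $I$ be a proper ideal of $A$. By Theorem \ref{ideals}, $I\subseteq I(J)$ for some maximal pair $J$. If $J\ne(0,0)$, then $I(J)=0$ by Proposition \ref{nonzero}(2). If $J=(0,0)$, then $I(J)=0$ by Proposition \ref{zero}. Hence $I=0$.
\end{proof}

\begin{corollary}\label{numerical}
If the amalgam is strict and cofinal, and $(\iota_1-1)(\iota_2-1)>1$, then $A$ is simple. In particular, if the amalgam is strict and one of the $A_i$ has no representation of finite index, then $A$ is simple if and only if the amalgam is cofinal.
\end{corollary}

\begin{proof}
Suppose that there is a subcritical weight, and put $\gamma_i=\inf c_i$. Subtracting $c_i(v)$ from both sides of \eqref{weight} gives $(\iota_i-1)\gamma_i\le\gamma_{i'}$ for both $i$. This contradicts the hypothesis.

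It remains to see that the amalgam is not dihedral. It suffices to show that $\iota_i\le2$ whenever $D$ maps onto $\calK(H_i^\circ)$. In that case we identify the two algebras. The operators $\theta_{\hat a,\hat b}$ with $a,b\in A_i^\circ$ span a dense algebraic ideal of $D$. So $1=\sum\theta_{\hat u_k,\hat v_k}=\sum\theta_{\hat v_k,\hat u_k}$ for some $u_k,v_k\in A_i^\circ$.

Put $z=\sum u_kv_k^*$. In every representation $\pi$ of $A_i$, the map $m$ is bounded, with $m^*\xi=\sum\hat u_k\otimes\pi(v_k)^*\xi$. Thus $mm^*=\pi(z)$. It follows that $z$ is central in $A_i$ and that $z\ge\iota_i-1$. Take a nonzero self-adjoint $a\in A_i^\circ$, and let $d=\theta_{\hat a,\hat a}\in D$. Then $dz=\sum a\Phi(au_k)v_k^*=a^2$, so
\[
(\iota_i-1)\|d\|\le\|d\,\Phi(z)\|=\|\Phi(a^2)\|=\|d\| .\qedhere
\]
\end{proof}

\begin{corollary}\label{simpleD}
Assume that $D$ is simple, that $A_1,A_2\ne D$, and that the amalgam is not dihedral. Then $A$ is simple if and only if $(\iota_1-1)(\iota_2-1)>1$.
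\end{corollary}

\begin{proof}
The amalgam is strict and cofinal, so the inequality is sufficient. Suppose that it fails, that is, $1/\iota_1+1/\iota_2\ge1$. Choose representations $\sigma_i$ of index $\iota_i$. They are faithful on $D$, so by \cite[Theorem 3.1]{Bla} the algebras $\sigma_i(A_i)$ have representations on a common Hilbert space that agree on $D$. With $X_i=1/\iota_i$, these form an exceptional representation.
\end{proof}

If $A_i$ is simple, all its representations have index $\iota_i$, and this number is called the index of $\Phi_i$.

\begin{corollary}\label{simplefactors}
Let $A_1$ and $A_2$ be simple, and let $D$ be any common proper unital C*-subalgebra with faithful conditional expectations. Then $A$ is simple, except possibly when both expectations have index two.
\end{corollary}

\begin{proof}
The amalgam is strict and cofinal. By Corollary \ref{numerical} it is enough to recall why $\iota_i\ge2$. Choose a self-adjoint $a\in A_i^\circ$ with $\|a_+\|=\|a\|=1$. Then $\Phi(a_+)=\Phi(a_-)\le1/2$, while $a_+\le\iota_i\Phi(a_+)$ if $\iota_i$ is finite.
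\end{proof}

The exception is needed, since $M_2(\C)*_{\C^2}M_2(\C)\cong M_2(C(\mathbb T))$ by \cite[Remark 4.7]{AG}.

\section{Relationships with earlier examples}\label{sect:examples}

\begin{example}
If $A_i$ contains unitaries $u_1,\dots,u_n$ with $\Phi(u_k^*u_l)=\delta_{kl}$, then $MM^*\ge n$ in every representation of finite index, so $\iota_i\ge n$. Thus Avitzour's three unitaries give $\iota_1\ge2$ and $\iota_2\ge3$. In their presence $A$ is simple if and only if the amalgam is cofinal, with no invariance condition on the unitaries. This covers all reduced crossed products of unital C*-algebras by nontrivial, nondihedral amalgams of groups.
\end{example}

\begin{example}
Let $D=\C$. An irreducible representation $\sigma$ of finite index is finite-dimensional, and $\Ind(\sigma)=\Tr(\rho^{-1})$, where $\rho$ is the density matrix of $\Phi_i$ on the corresponding summand of $A_i^{**}$. For a trace giving mass $\alpha$ to a summand $M_n(\C)$, this is $n^2/\alpha$. Corollary \ref{simpleD} then reduces to the criteria of Dykema \cite{Dyk} and Ivanov \cite{Iva1} for two finite-dimensional algebras.
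\end{example}

For HNN extensions, sufficient conditions for simplicity involving unitaries were given by Ueda \cite{Ueda}.

\begin{corollary}\label{hnn}
Let $B$ be a unital C*-algebra, let $D_1,D_2\subseteq B$ be simple unital subalgebras with faithful conditional expectations, and let $\theta\colon D_1\to D_2$ be an isomorphism. If $D_1\ne B$ or $D_2\ne B$, then the reduced HNN extension $G$ of $B$ along $\theta$ is simple.
\end{corollary}

\begin{proof}
By \cite{Ueda}, $M_2(G)$ is the reduced amalgamated product of $A_1=M_2(B)$ and $A_2=M_2(D_1)$ over $D=D_1\oplus D_2$. Here $D$ is embedded diagonally, using $\theta^{-1}$ in the case of $A_2$, and the expectations are the natural ones. Both $A_i^\circ$ contain the unitary $u=e_{12}+e_{21}$. So the amalgam is strict and $\iota_i\ge2$.

Say $D_1\ne B$, and choose $0\ne a\in e_{11}A_1^\circ e_{11}$. Suppose that a representation $\sigma$ of $A_1$ on $K$ has index $2$. Then $m$ is a contraction mapping $\hat u\otimes K$ isometrically onto $K$, so it vanishes on the orthogonal complement. Hence $\sigma$ kills $a$ and $(a^*a)^\circ$, and therefore the nonzero element $\Phi(a^*a)$ of $D_1$. It follows that $\sigma(e_{11})=0$, which is absurd. Thus $\iota_1>2$.

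If $D_2=B$, both $A_i$ are simple and the amalgam is cofinal. Suppose $D_2\ne B$, and let $J$ be an invariant pair with $D_k\subseteq J_i$. Using $u$, we get $D_{k'}\subseteq J_{i'}$. If $i=1$, using $e_{kk}A_1^\circ e_{kk}$ we also get $D_k\subseteq J_2$. These implications show that $(0,0)$ is the only proper invariant pair. Now apply Corollary \ref{numerical}.
\end{proof}

\begin{remark}\label{finite}
When $D$ is finite-dimensional, strictness can be arranged. Cutting by a full projection of $D$, we may take $D=\C^V$ with $V$ finite. If $D\subseteq A_2$ is not strict, some minimal projection $v$ of $D$ annihilates $A_2^\circ$. Put $e=1-v$. If $e=0$ then $A=A_1$. Otherwise $eAe$ is generated by $eA_1e$ and $eA_2e$, so it is their reduced amalgamated product over $eD$.

The projection $e$ is full in $A$ exactly when it is full in $A_1$, since $\Psi_1$ is multiplicative modulo the ideal of $A_1$ generated by $e$. So $A$ is simple if and only if $e$ is full in $A_1$ and $eAe$ is simple. After finitely many such steps we reach a strict amalgam or a corner of one $A_i$.

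If the $A_i$ are also finite-dimensional, then Theorem \ref{main}(3) is a finite test. There are finitely many pairs of ideals, and finitely many systems \eqref{weight}. Their nonzero coefficients are $\iota(\sigma,v)=\Tr(\rho_{\sigma,v}^{-1})$, where $\rho_{\sigma,v}$ is the density of the state $\Phi|_{vA_iv}$ on the summand $\sigma(vA_iv)$.
\end{remark}

\begin{example}\label{separated}
Let $(E,C)$ be a finite separated graph with at most two sets in each $C_v$. Divide $C$ into two families, each having at most one set at each vertex. Let $E_1,E_2$ be the corresponding subgraphs, both with vertex set $E^0$. By \cite[Lemma 3.6 and Theorem 3.8]{AG}, $\Cred(E,C)$ is the reduced amalgamated product of $C^*(E_1)$ and $C^*(E_2)$ over $\C^{E^0}$.

Suppose that these two graph algebras are simple. One of index two has an irreducible representation of dimension at most two, and so is $M_2(\C)$. By Corollary \ref{simplefactors}, $\Cred(E,C)$ is simple unless both are $M_2(\C)$. This contains the simplicity statements in \cite[Propositions 4.2, 4.6 and Remark 4.7]{AG}. For the separated graph $(E(1,n),C(1,n))$ considered there, with $n>1$, the algebra is $M_2(\calO_n)$. Taking $A_1=M_{n+1}(\C)$ and $A_2=M_2(\C)$, one finds the nonzero maximal pair $(\C w,\C v)$.
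\end{example}

Our last example shows that the numbers $\iota_i$ alone do not decide simplicity.

\begin{example}
Let $A_1=A_2=M_2(\C)\oplus\C$ and $D=\C v\oplus\C w$, where $v=(e_{11},1)$ and $w=(e_{22},0)$. Let $\Phi_i$ send $(e_{11},0)$ to $\alpha_iv$, where $0<\alpha_i<1$. The amalgam is strict and not dihedral, and $(0,0)$ is the only proper invariant pair. The algebra $A_i$ has a two-dimensional irreducible representation $\sigma_i$ and a character $\chi_i$, with
\[
\iota(\sigma_i,v)=1/\alpha_i,\qquad\iota(\sigma_i,w)=1,\qquad\iota(\chi_i,v)=1/(1-\alpha_i).
\]

Any subcritical weight has $v\in S$. If also $w\in S$, then \eqref{weight} at $w$ gives $c_i(w)\ge c_{i'}(v)/\alpha_{i'}>c_{i'}(v)$. So in either case \eqref{weight} at $v$ cannot hold with $\sigma_i$, and must hold with $\chi_i$. This is possible exactly when $\alpha_1+\alpha_2\le1$. Hence $A$ is simple if and only if $\alpha_1+\alpha_2>1$.

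For $(\alpha_1,\alpha_2)=(9/10,1/5)$ the algebra is simple, and for $(10/19,1/5)$ it is not. In both cases $\iota_1=19/9$ and $\iota_2=5/4$.
\end{example}

\section{Problems}\label{sect:problems}

\begin{openproblem}
Describe the whole ideal lattice of $A$ in terms of invariant pairs and representations of finite index. Theorem \ref{ideals} mainly gives information about the maximal ideals.
\end{openproblem}

\begin{openproblem}
Extend Theorem \ref{main} to expectations that only have faithful GNS representations, and to amalgams over infinite-dimensional algebras that are not strict. Faithfulness enters in Propositions \ref{nonzero} and \ref{zero}, and the reduction in Remark \ref{finite} relies on the finiteness of $V$.
\end{openproblem}

\begin{openproblem}
Find a criterion of the same kind for every tracial state of $A$ to factor through $\Phi$.
\end{openproblem}

\end{document}
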